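\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exe}[theo]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ent}{\mathsf{S}}
\newcommand{\oP}{\mathsf{P}}
\newcommand{\oI}{\mathsf{I}}
\newcommand{\oM}{\mathsf{M}}
\newcommand{\oR}{\mathsf{R}}
\newcommand{\Qi}{Q^{\circ}}
\newcommand{\Qc}{\overline{Q}}
\newcommand{\norm}[1]{\left\|#1\right\|}
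\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\title{Continuum limit of Langevin dynamics for gradient interfaces:\\ arbitrary convex potentials and a convergence rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quantitative hydrodynamic limit for the Langevin dynamics of the $\nabla\phi$ interface model with an arbitrary convex confining potential, on the discrete torus of side $N$ in dimension $d\ge2$. The potential need not be smooth, even, strictly convex or finite, and it may grow at any rate. For Lipschitz initial profiles whose slopes stay away from the constraints, the rescaled interface lies within $O(N^{-1/3})$ of the gradient flow of the surface tension in $C([0,T];L^2)$, with Gaussian tails. For general $L^2$ profiles we obtain almost sure convergence. The result covers the lattice $p$-Laplacian driven by white noise for all $p\ge1$, and reflected Brownian motion in the polytope of Lipschitz functions. The proof applies to the law of the interface an $L^2$ error estimate based on monotonicity alone, used by El Bouchairi, Fadili and Elmoataz for $p$-Laplacian evolutions on graphs. The consistency error is controlled by two inequalities between free energies, which also show that the surface tension of a box of side $\ell$ is within $O(1/\ell)$ of its limit.
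\end{abstract}

\noindent\textbf{Key words.} Hydrodynamic limit; $\nabla\phi$ interface model; $p$-Laplacian; surface tension; log-concavity.

\smallskip
\noindent\textbf{AMS subject classifications.} 60K35, 82C24, 35K65, 47H05.

\section{Introduction}

\subsection{Problem formulation}

This paper is concerned with the large-scale behaviour of a nonlinear diffusion on a lattice driven by white noise. Let $d\ge2$ and $\Lambda_N=(\Z/N\Z)^d$. To an interface $\phi:\Lambda_N\to\R$ we attach its gradient and its energy,
\[
\nabla\phi(x)=\big(\phi(x+e_i)-\phi(x)\big)_{1\le i\le d},\qquad H(\phi)=\sum_{x\in\Lambda_N}V(\nabla\phi(x)).
\]
The Langevin dynamics of the $\nabla\phi$ model is
\begin{equation}\tag{$\mathcal P_N$}\label{PN}
d\phi_t\in-\partial H(\phi_t)\,dt+\sqrt2\,dB_t,\qquad \phi_0\text{ given},
\end{equation}
where $B$ is a standard Brownian motion in $\R^{\Lambda_N}$ and $\partial H$ is the subdifferential of $H$. Our only hypotheses on the potential are the following.
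\begin{enumerate}[label=(\textbf{H.\arabic*}),leftmargin=4em,nosep]
\item $V:\R^d\to\R\cup\{+\infty\}$ is convex and lower semicontinuous.\label{H1}
\item $V$ is finite in a neighbourhood of the origin.\label{H2}
\item $V(\xi)\to+\infty$ as $|\xi|\to+\infty$.\label{H3}
\end{enumerate}
They are in force throughout. We denote by $D$ the interior of $\{V<+\infty\}$. An interface is \emph{admissible} if $\nabla\phi(x)\in\overline D$ for all $x$.

Under diffusive scaling, the interface becomes the function
\begin{equation}\label{eq:uN}
u_N(t,x)=N^{-1}\phi_{N^2t}(\lfloor Nx\rfloor),\qquad x\in\T=\R^d/\Z^d .
\end{equation}
The hydrodynamic limit is the statement that $u_N$ converges to the solution of
\begin{equation}\tag{$\mathcal P$}\label{P}
\partial_tu\in\dive\big(\partial\sigma(\nabla u)\big),\qquad u(0)=u_0,
\end{equation}
where $\sigma$ is the surface tension of the model, defined in Section~\ref{sec:tension}. The noise is absent from \eqref{P}, but it is responsible for the change of nonlinearity from $V$ to $\sigma$.

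Funaki and Spohn \cite{FS} proved this statement for uniformly convex potentials with bounded second derivative. The equilibrium theory is known for general convex potentials \cite{Sheffield}, so it is natural to ask whether the dynamics needs anything beyond convexity. To our knowledge, the published results leave out such basic models as the solid-on-solid potential $\sum_i|\xi_i|$, the potentials $\sum_i|\xi_i|^p$ with $1<p<2$, and the hammock potential of \cite{BLL}, which describes uniformly random Lipschitz functions.

\subsection{Contributions}

We show that convexity is enough, and that it gives a rate which does not depend on the potential or on the dimension. Let $u_0$ be Lipschitz, with gradient in a compact subset of $D$. Theorem~\ref{thm:main} states that, for every admissible $\phi_0$, all large $N$ and all $T,s>0$,
\[
\norm{u_N-u}_{C([0,T];L^2(\T))}\le\norm{u_N(0)-u_0}_{L^2(\T)}+C(1+T)N^{-1/3}+s
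\]
with probability at least $1-\exp(-N^ds^2/(4T))$. No local equilibrium or entropy bound is required of the initial state. As a consequence, the hydrodynamic limit holds almost surely for every sequence of admissible initial states that converges in $L^2$ after rescaling (Corollary~\ref{cor:general}).

The main static ingredient is Theorem~\ref{thm:tension}. It shows that the free energy of a box of side $\ell$ with affine boundary values is within $O(1/\ell)$ of $\sigma$, and that no other boundary values with the same mean slope can do better by more than $O(1/\ell)$. We need no infinite-volume Gibbs measure, no regularity of $\sigma$ and no estimate on the linearized dynamics.

\subsection{Relation to prior work}

The theorem of \cite{FS} was extended to Dirichlet conditions in \cite{Nishikawa}, and to certain non-convex perturbations of uniformly convex potentials in \cite{DNV}. The closest results to ours are quantitative. Armstrong and Dario \cite{AD} obtained the rate $N^{-1/2}$, with a logarithmic correction when $d=2$, for uniformly convex potentials with Lipschitz derivative. Dario \cite{Dario} obtained a quantitative limit for twice differentiable convex potentials which may degenerate on a bounded set and whose second derivative grows polynomially at infinity. Both works rely on parabolic estimates for equations with coefficients $D^2V(\nabla\phi)$. For the solid-on-solid and hammock potentials, $D^2V$ vanishes wherever it is defined. We remove all conditions of smoothness, ellipticity and growth. Within the uniformly convex class our exponent is smaller than that of \cite{AD}, and we do not claim that $1/3$ is optimal. Equilibrium results for convex and non-convex potentials can be found in \cite{DGI,Sheffield,BCS}.

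Our starting point is the method of El Bouchairi, Fadili and Elmoataz \cite{EFE} for $p$-Laplacian evolutions on sparse graphs. They differentiate the squared $L^2$ distance between the discrete and continuum solutions, drop the term whose sign is given by monotonicity, and bound what remains as a consistency error. The operator is never assumed Lipschitz, which lets them reach $p=1$. (An $L^2$ monotonicity argument is also central in \cite{FS}, where it is combined with the classification of Gibbs measures.) Applied to the paths of \eqref{PN}, this method gives nothing, because the It\^o correction is of order one after rescaling. We apply it to the law of $\phi_t$. The law is the Wasserstein gradient flow of a convex free energy \cite{JKO,AGS}, so monotonicity is still available, and the consistency error becomes a difference of free energies.

Gradient flow structures have been used for scaling limits before, see \cite{SS,ASZ} and the recent work \cite{MS}. Convexity of a coarse-grained free energy yields a quantitative hydrodynamic limit for a conservative one-dimensional model in \cite{GOVW}. Our error functional is an $L^2$ version of Kuznetsov's doubling of variables \cite{Kuznetsov}, and the average over all translates of a box is akin to Steklov smoothing in homogenization \cite{ZP}. The free energy comparisons rest on inequalities of Shearer \cite{CGFS}, Pr\'ekopa (see \cite{BL}) and Barthe \cite{Barthe}.

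\subsection{Paper organization}

Section~\ref{sec:prelim} fixes notation and gathers the tools on entropy and log-concavity. In Section~\ref{sec:tension} we construct the surface tension and bound its finite-size error. Section~\ref{sec:wp} deals with the well-posedness of \eqref{PN} and \eqref{P}. The discrete and continuum energies are compared in Section~\ref{sec:energy}, and the error bounds are proved in Section~\ref{sec:error}. Section~\ref{sec:appl} specializes them to some classical models.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notations}

We set $\T_N=\R^d/N\Z^d$ and identify functions on $\Lambda_N$ or $\T_N$ with periodic functions. The symbol $\nabla$ is the difference operator on lattice functions, and the usual gradient on functions of a continuous variable. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and scalar product, also on $\R^{\Lambda_N}$, and $|S|$ for the cardinality of a finite set. For a random lattice function, $\Var(\chi)=\E|\chi-\E\chi|^2$. For $\xi\in\R^d$ we put $H_\xi(\chi)=\sum_{x\in\Lambda_N}V(\xi+\nabla\chi(x))$.

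Given an integer $\ell\ge2$, we use the boxes
\[
Q=\{0,\dots,\ell-1\}^d,\qquad \Qi=\{1,\dots,\ell-1\}^d,\qquad \Qc=\{0,\dots,\ell\}^d,\qquad \partial Q=\Qc\setminus\Qi .
\]
The set $\partial Q$ is connected because $d\ge2$. Elements of $\R^{\Qi}$ are extended by zero, so their gradients are supported in $Q$. When boxes are placed in $\Lambda_N$, we always assume $N>\ell$.

By \ref{H1} and \ref{H3}, $V$ grows at least linearly. Adding a constant to $V$ does not affect \eqref{PN}, and only adds the same constant to $\sigma$. We may therefore assume that, for some $a\in(0,1]$,
\begin{equation}\label{eq:normal}
V(\xi)\ge2a|\xi|+2\log(2/a)>0\qquad\text{for all }\xi\in\R^d .
\end{equation}
Constants $C_d$ depend only on $d$. Constants $C$ may also depend on $V$ and on a given compact set $\K\subset D$.

\subsection{Projector and injector}

Let $b=\ell^{-1}\mathbf 1_{[0,\ell)}$, $\vartheta=b*\mathbf 1_{[0,1]}$ and $\theta(y)=\prod_{i=1}^d\vartheta(y_i)$. For $w$ on $\T_N$ and $g$ on $\Lambda_N$, define
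\[
\oP w(z)=\int_{\R^d}\theta(z-y)w(y)\,dy,\qquad \oI g(y)=\sum_{z\in\Z^d}\theta(z-y)g(z),\qquad \oM g(x)=\ell^{-d}\sum_{y\in Q}g(x-y).
\]
The injector $\oI$ is the adjoint of the projector $\oP$, and $\oM^*g(z)$ is the mean of $g$ over $z+Q$. We set $\oR=\oM\oP$, so that $\oR^*=\oI\oM^*$. Since $\int\theta=1$ and $\sum_z\theta(z-y)=1$, all these operators are positive and preserve constants and total mass. Jensen's inequality then gives, for every convex $f\ge0$ and vector-valued $A$,
\begin{equation}\label{eq:jensen}
\sum_{\Lambda_N}f(\oP A)\le\int_{\T_N}f(A),\qquad \int_{\T_N}f(\oI A)\le\sum_{\Lambda_N}f(A).
\end{equation}

\begin{lem}\label{lem:proj}
Let $w$ be Lipschitz on $\T_N$ and $g\in\R^{\Lambda_N}$. Then
\begin{enumerate}[label={\rm(\roman*)},nosep]
\item $|\nabla\oP w-\oP\nabla w|\le C_d\ell^{-1}\norm{\nabla w}_\infty$ on $\Lambda_N$;
\item $\int_{\T_N}|\nabla\oI g-\oI\nabla g|\le C_d\ell^{-1}\sum_{\Lambda_N}|\nabla g|$;
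\item $|\oR w(\lfloor y\rfloor)-w(y)|\le C_d\ell\norm{\nabla w}_\infty$ for all $y$, and $0\le\norm{w}_{L^2(\T_N)}^2-|\oR w|^2\le C_d\ell^2N^d\norm{\nabla w}_\infty^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\nabla_i\oP w(z)=\int_0^1\!\int\theta(z+se_i-y)\partial_iw(y)\,dy\,ds$, and $\norm{\partial_i\theta}_{L^1}\le2/\ell$.

(ii) Let $\theta^i$ be obtained from $\theta$ by replacing its $i$th factor by $b$. Since $\vartheta'=b-b(\cdot-1)$, a summation by parts gives $\partial_i\oI g(y)=\sum_z\theta^i(z-y)\nabla_ig(z)$. Moreover $\norm{\theta^i-\theta}_{L^1}=\norm{b-\vartheta}_{L^1}=1/\ell$.

(iii) The value $\oR w(x)$ is an average of $w$ over points within distance $C_d\ell$ of $x$. This gives the first bound. The second follows from $\norm{w}_{L^2(\T_N)}^2-|\oR w|^2=\sum_x\big(\oR(w^2)(x)-(\oR w(x))^2\big)$.
\end{proof}

\subsection{Entropy and log-concave measures}

For a random vector $X$ with finite second moment and density $\rho$, let $\Ent(X)=-\int\rho\log\rho$. We set $\Ent(X)=-\infty$ if there is no density. If $\Ent(X)$ is finite, so are all entropies and conditional entropies of subfamilies of its coordinates. We use the chain rule, subadditivity, and the following classical facts.
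\begin{enumerate}[label=(F.\arabic*),leftmargin=4em]
\item\label{F1} (Gibbs) If $U\ge0$ and $\int e^{-U}<+\infty$, then $\E U(X)-\Ent(X)\ge-\log\int e^{-U}$. Equality holds when $X$ has density proportional to $e^{-U}$.
\item\label{F2} (Shearer \cite{CGFS}) If every index belongs to exactly $n$ of the sets $S_z$, then $n\Ent(X)\le\sum_z\Ent(X_{S_z})$. This follows by applying the chain rule in one fixed order to every term.
\item\label{F3} (Pr\'ekopa \cite{BL}) Marginals of log-concave functions are log-concave.
\item\label{F4} (Brascamp--Lieb \cite{BL}) If $X$ has density proportional to $e^{-U}$ and $U-\frac\lambda2|\cdot|^2$ is convex, with $\lambda>0$, then $\Var\langle g,X\rangle\le|g|^2/\lambda$ for all $g$.
\item\label{F5} (Borell \cite{Borell}) A real random variable with a log-concave density satisfies $\E X^2\le c\,(\E|X|)^2$, where $c$ is an absolute constant.
\end{enumerate}

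The next lemma is the case of coordinate subspaces in Barthe's inequality \cite{Barthe}.

\begin{lem}\label{lem:barthe}
Let $(S_z)$ be a finite family of subsets of a finite set $\Lambda$, such that every point of $\Lambda$ lies in exactly $n$ of them. Let $f$ on $\R^\Lambda$ and $f_z$ on $\R^{S_z}$ be nonnegative Borel functions, bounded by Gaussian functions. Suppose that $f\big(\frac1n\sum_z\chi_z\big)\ge\prod_zf_z(\chi_z)^{1/n}$ for all $\chi_z\in\R^{S_z}$, extended by zero. Then $\int f\ge\prod_z\big(\int f_z\big)^{1/n}$.
\end{lem}

\begin{proof}
Fix $x\in\Lambda$ and freeze all the variables $\chi_z(y)$ with $y\ne x$. Apply the one-dimensional Pr\'ekopa--Leindler inequality, with equal weights, to the $n$ functions $f_z$ such that $x\in S_z$. The other $f_z$ are constant factors. This shows that the functions obtained by integrating out the coordinate $x$ satisfy the hypothesis on $\Lambda\setminus\{x\}$. We conclude by induction.
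\end{proof}

For a random $\chi\in\R^{\Lambda_N}$ with finite second moment, $\xi\in\R^d$ and $\lambda>0$, we define the free energies
\[
\F(\chi)=\E H(\chi)-\Ent(\chi),\qquad \J_{\xi,\lambda}(\chi)=\E H_\xi(\chi)+\frac\lambda2\Var(\chi)-\Ent(\chi).
\]
They depend only on the law of $\chi$.

\begin{lem}\label{lem:tree}
Suppose that $\J_{\xi,\lambda}(\chi)<+\infty$.
\begin{enumerate}[label={\rm(\roman*)},nosep]
\item If $\mathcal T$ is a nearest-neighbour tree with vertex set $S\subset\Lambda_N$ and $x_0\in S$, then
\[
\Ent(\chi_S)\le\frac12\sum_{\{x,x+e_i\}\in\mathcal T}\E V(\xi+\nabla\chi(x))+\frac\lambda2\Var(\chi(x_0))+\frac12\log\frac{2\pi}\lambda .
\]
\item We have $\frac12\E H_\xi(\chi)\le\J_{\xi,\lambda}(\chi)+\frac12\log\frac{2\pi}\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The linear map sending $\chi_S$ to $\chi(x_0)$ and the increments along $\mathcal T$ has determinant $\pm1$. Hence $\Ent(\chi_S)$ is at most the sum of the entropies of these variables. By \ref{F1} and \eqref{eq:normal},
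\[
\Ent(\nabla_i\chi(x))\le a\,\E|\xi_i+\nabla_i\chi(x)|+\log(2/a)\le\tfrac12\E V(\xi+\nabla\chi(x)).
\]
For $\chi(x_0)$, use \ref{F1} with a quadratic $U$.

(ii) Identify $\Lambda_N$ with $\{0,\dots,N-1\}^d$. Join every $x\neq(N-1,\dots,N-1)$ to $x+e_i$, where $i$ is the first index with $x_i<N-1$. This defines a spanning tree in which each $x$ is the base point of at most one edge. Apply (i) to it.
\end{proof}

\section{The surface tension}\label{sec:tension}

\subsection{Finite-volume free energies}

For $A:Q\to\R^d$ and $\lambda\ge0$, the free energy of the box is
\[
F_\ell(A,\lambda)=-\frac1{|\Qi|}\log\int_{\R^{\Qi}}\exp\Big(-\sum_{y\in Q}V\big(A(y)+\nabla\chi(y)\big)-\frac\lambda2|\chi|^2\Big)\,d\chi .
\]
For $A:\Lambda_N\to\R^d$ and $\lambda>0$, the free energy of the torus is
\[
G_N(A,\lambda)=-\frac1{N^d}\log\int_{\R^{\Lambda_N}}\exp\Big(-\sum_{x\in\Lambda_N}V\big(A(x)+\nabla\chi(x)\big)-\frac\lambda2|\chi|^2\Big)\,d\chi .
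\]
We identify $\xi\in\R^d$ with the corresponding constant field. The usual finite-volume surface tension is $\sigma_\ell(\xi)=F_\ell(\xi,0)$. Taking the increments $\chi(y)-\chi(y-e_1)$, $y\in\Qi$, as integration variables and using \eqref{eq:normal}, we see that $F_\ell\ge0$. By \ref{F3}, $F_\ell$ is convex in $A$. By monotone convergence, $F_\ell(A,\lambda)$ decreases to $F_\ell(A,0)$ as $\lambda\downarrow0$.

\subsection{Gluing and cutting}

The next two lemmas compare the torus with all translates of the box at once. They use no cut-off function, which is why $V$ may be infinite or grow arbitrarily fast.

\begin{lem}[Gluing]\label{lem:glue}
Let $A_z:Q\to\R^d$ be given for each $z\in\Lambda_N$, and set $A(x)=\ell^{-d}\sum_{y\in Q}A_{x-y}(y)$. Then, for $\lambda>0$,
\[
G_N(A,\lambda)\le N^{-d}\sum_{z\in\Lambda_N}F_\ell(A_z,\lambda)+\frac{2d}\ell .
\]
\end{lem}

\begin{proof}
Write $e^{-U}$ and $e^{-U_z}$ for the integrands defining $G_N(A,\lambda)$ and $F_\ell(A_z,\lambda)$. Given $\chi_z\in\R^{\Qi}$, $z\in\Lambda_N$, let $\chi=\ell^{-d}\sum_z\chi_z(\cdot-z)$. As $\chi_z$ and $\nabla\chi_z$ are supported in $Q$,
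\[
\chi(x)=\ell^{-d}\sum_{y\in Q}\chi_{x-y}(y),\qquad A(x)+\nabla\chi(x)=\ell^{-d}\sum_{y\in Q}\big(A_{x-y}(y)+\nabla\chi_{x-y}(y)\big).
\]
Both are convex combinations. Put $n=|\Qi|$ and $\kappa=n\ell^{-d}<1$. By convexity, and because $U_z\ge0$,
\[
U(\chi)\le\ell^{-d}\sum_zU_z(\chi_z)\le\frac1n\sum_zU_z(\chi_z).
\]
Every site lies in exactly $n$ of the sets $z+\Qi$, and $\chi=\kappa\cdot\frac1n\sum_z\chi_z(\cdot-z)$. Lemma~\ref{lem:barthe}, applied to $f=e^{-U(\kappa\,\cdot)}$, gives
\[
\kappa^{-N^d}\int e^{-U}\ge\prod_z\Big(\int e^{-U_z}\Big)^{1/n}.
\]
It remains to take logarithms and to note that $-\log\kappa=-d\log(1-1/\ell)\le2d/\ell$.
\end{proof}

\begin{lem}[Cutting]\label{lem:cut}
Let $\lambda\in(0,1]$ and $\J_{\xi,\lambda}(\chi)<+\infty$. Set $m=\E\chi$ and $A_z(y)=\xi+\nabla m(z+y)$ for $y\in Q$. Then
\[
\sum_{z\in\Lambda_N}F_\ell(A_z,\lambda)\le c_\ell\,\J_{\xi,\lambda}(\chi)+\frac{N^d}{|\Qi|}\log\frac{2\pi}\lambda,\qquad\text{where }c_\ell=\frac{|\Qc|+|\partial Q|}{|\Qi|}\in\Big[1,1+\frac{C_d}\ell\Big].
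\]
\end{lem}

\begin{proof}
For $\eta\in\R^{\Qc}$, let
\[
U_z(\eta)=\sum_{y\in Q}V\big(A_z(y)+\nabla\eta(y)\big)+\frac\lambda2\sum_{y\in\Qi}\eta(y)^2 .
\]
For $g\in\R^{\partial Q}$, let $\Phi_z(g)=-\log\int e^{-U_z(\eta)}\,d\eta_{\Qi}$, where $\eta=g$ on $\partial Q$. The function $\Phi_z$ is bounded below, it is convex by \ref{F3}, and $\Phi_z(0)=|\Qi|F_\ell(A_z,\lambda)$.

Let $\eta^z$ be the restriction of $(\chi-m)(z+\cdot)$ to $\Qc$. It is centred. We apply \ref{F1} conditionally on $\eta^z_{\partial Q}$, and then Jensen's inequality to $\Phi_z$:
\begin{equation}\label{eq:cutz}
\E U_z(\eta^z)-\Ent(\chi_{z+\Qc})+\Ent(\chi_{z+\partial Q})\ge\E\Phi_z(\eta^z_{\partial Q})\ge|\Qi|F_\ell(A_z,\lambda).
\end{equation}
We now sum over $z$. The definition of $U_z$ and \ref{F2} give
\[
\sum_z\E U_z(\eta^z)=|Q|\,\E H_\xi(\chi)+|\Qi|\frac\lambda2\Var(\chi),\qquad \sum_z\Ent(\chi_{z+\Qc})\ge|\Qc|\,\Ent(\chi).
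\]
Fix a spanning tree of $\partial Q$ and apply Lemma~\ref{lem:tree}(i) to its translates, with $x_0=z$. We get
\[
\sum_z\Ent(\chi_{z+\partial Q})\le\frac{|\partial Q|}2\E H_\xi(\chi)+\frac\lambda2\Var(\chi)+\frac{N^d}2\log\frac{2\pi}\lambda .
\]
Since $|Q|\le|\Qc|$ and $|\Qi|+1\le|\Qc|$, it follows from \eqref{eq:cutz} that
\[
|\Qi|\sum_zF_\ell(A_z,\lambda)\le|\Qc|\,\J_{\xi,\lambda}(\chi)+\frac{|\partial Q|}2\E H_\xi(\chi)+\frac{N^d}2\log\frac{2\pi}\lambda .
\]
We conclude with Lemma~\ref{lem:tree}(ii) and $|\partial Q|\le N^d$.
\end{proof}

\subsection{Existence and finite-size error}

Whenever $G_M(\xi,\lambda)<+\infty$, let $\gamma_{M,\xi,\lambda}$ be the probability measure on $\R^{\Lambda_M}$ with density proportional to $\exp(-H_\xi(\chi)-\frac\lambda2|\chi|^2)$. It is invariant under lattice translations, and under the reflection that reverses the spatial mean of $\chi$ and fixes $\nabla\chi$. It is therefore centred. We first bound the cost of the quadratic term.

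\begin{lem}\label{lem:mass}
Let $\K\subset D$ be compact and $\xi\in\K$. If $0<\lambda'<\lambda\le1$ and $M\ge2(\lambda')^{-1/4}$, then
\[
G_M(\xi,\lambda)\le G_M(\xi,\lambda')+C\sqrt\lambda .
\]
\end{lem}

\begin{proof}
Let $s\in[\lambda',\lambda]$, let $\chi$ have law $\gamma_{M,\xi,s}$, and write $U=H_\xi+\frac s2|\cdot|^2$ and $Z=\int e^{-U}$. By convexity,
\[
2^{M^d}Z=\int e^{-U(\eta/2)}\,d\eta\ge e^{-U(0)/2}\,Z\,\E e^{U(\chi)/2}.
\]
Jensen's inequality gives $\E U(\chi)\le M^d(V(\xi)+2)$. By translation invariance and \eqref{eq:normal}, $\E|\nabla\chi(0)|\le C$. Each $\nabla_i\chi(0)$ is log-concave by \ref{F3}, so \ref{F5} yields $\E|\nabla\chi(0)|^2\le C$.

Let $r=\lceil s^{-1/4}\rceil\le M$, and let $\bar\chi$ be the mean of $\chi$ over $\{0,\dots,r-1\}^d$. Summing increments along lattice paths, we find $\E(\chi(0)-\bar\chi)^2\le Cr^2$. By \ref{F4}, $\E\bar\chi^2\le s^{-1}r^{-d}\le s^{-1}r^{-2}$. Hence
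\[
\partial_sG_M(\xi,s)=\tfrac12\E\chi(0)^2\le Cs^{-1/2},
\]
and the claim follows by integration.
\end{proof}

\begin{theo}\label{thm:tension}
The following hold.
\begin{enumerate}[label={\rm(\roman*)},nosep]
\item For every $\xi\in\R^d$, the limit $\sigma(\xi)=\lim_{\ell\to\infty}\sigma_\ell(\xi)$ exists in $[0,+\infty]$. The function $\sigma$ is convex, and finite on $D$.
\item For every $\ell\ge2$ and every $A:Q\to\R^d$ with mean $\xi$,
\[
\sigma(\xi)\le F_\ell(A,0)+\frac{2d}\ell .
\]
\item If $\K\subset D$ is compact, then for all $\xi\in\K$ and $\ell\ge2$,
\[
F_\ell(\xi,\ell^{-2})\le\sigma(\xi)+\frac C\ell .
\]
In particular $|\sigma_\ell-\sigma|\le C/\ell$ on $\K$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\lambda\in(0,1]$ and $M>\ell$. If $\chi$ has law $\gamma_{M,\xi,\lambda}$, then $\E\chi=0$, and $\J_{\xi,\lambda}(\chi)=M^dG_M(\xi,\lambda)$ by \ref{F1}. Lemma~\ref{lem:cut} gives
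\begin{equation}\label{eq:a}
F_\ell(\xi,\lambda)\le c_\ell\,G_M(\xi,\lambda)+\frac{\log(2\pi/\lambda)}{(\ell-1)^d},
\end{equation}
which is also true when the right-hand side is infinite. Next, let $A$ be a field with mean $\xi$ on the box of side $n<M$. Lemma~\ref{lem:glue}, with all $A_z$ equal to $A$, gives
\begin{equation}\label{eq:b}
G_M(\xi,\lambda)\le F_n(A,\lambda)+\frac{2d}n .
\end{equation}

(i)--(ii) Combine $\sigma_\ell(\xi)\le F_\ell(\xi,\lambda)$ with \eqref{eq:a} and \eqref{eq:b}, for $M=\ell+n$. Letting $\ell\to\infty$ and then $\lambda\to0$, we obtain
\[
\limsup_{\ell\to\infty}\sigma_\ell(\xi)\le F_n(A,0)+\frac{2d}n .
\]
The choice $A=\xi$ and $n\to\infty$ shows that the limit exists, and the same inequality is then (ii). Convexity passes to the limit. Finally, $\sigma\le\sigma_2+d$, and $\sigma_2$ is finite on $D$.

(iii) Take $\lambda=\ell^{-2}$, $\lambda'<\lambda$ and $M$ large. By \eqref{eq:a}, Lemma~\ref{lem:mass}, and \eqref{eq:b} with $\lambda'$ in place of $\lambda$,
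\[
F_\ell(\xi,\ell^{-2})\le c_\ell\Big(F_n(\xi,\lambda')+\frac{2d}n+\frac C\ell\Big)+\frac{\log(2\pi\ell^2)}{(\ell-1)^d}.
\]
The last term is at most $C_d/\ell$ because $d\ge2$. Let $\lambda'\to0$ and then $n\to\infty$. Since $c_\ell\le1+C_d/\ell$ and $\sigma$ is bounded on $\K$, the first claim follows. The second follows from it, from $\sigma_\ell(\xi)\le F_\ell(\xi,\ell^{-2})$ and from (ii).
\end{proof}

\section{Well-posedness}\label{sec:wp}

\subsection{The discrete problem}

The function $H$ is convex and lower semicontinuous. Its domain has non-empty interior by \ref{H2}, and the closure of this domain is the set of admissible interfaces. We rely on C\'epa's theorem \cite{Cepa98}, see also \cite[Chapter~4]{PR}. For every admissible $\phi_0$ and every continuous path $B$ with $B_0=0$, there is a unique continuous pair $(\phi,K)$, with $\phi_t$ admissible and $K$ locally of bounded variation, such that $\phi_t=\phi_0+\sqrt2B_t-K_t$ and
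\begin{equation}\label{eq:skorokhod}
\int_s^t\langle\psi_r-\phi_r,dK_r\rangle+\int_s^tH(\phi_r)\,dr\le\int_s^tH(\psi_r)\,dr
\end{equation}
for all $s<t$ and all continuous paths $\psi$. The path $\phi$ depends continuously on $(\phi_0,B)$, and is adapted. When $B$ is a Brownian motion, it is by definition the solution of \eqref{PN}.

\begin{lem}\label{lem:paths}
\begin{enumerate}[label={\rm(\roman*)},nosep]
\item If $\phi$ and $\phi'$ are driven by $B$ and $B+g$, with $g$ absolutely continuous, then
\[
|\phi_t-\phi'_t|\le|\phi_0-\phi_0'|+\sqrt2\int_0^t|\dot g_r|\,dr .
\]
\item If $\phi$ solves \eqref{PN} with $\phi_0$ independent of $B$, then for every deterministic $\psi\in\R^{\Lambda_N}$, $s\ge0$ and $\tau>0$,
\[
\E\sup_{s\le t\le s+\tau}|\phi_t-\psi|^2\le C\Big(\E|\phi_s-\psi|^2+\tau\big(H(\psi)+N^d\big)\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Testing \eqref{eq:skorokhod} for each solution with the other gives $\langle\phi-\phi',dK-dK'\rangle\ge0$. Hence $\frac12d|\phi-\phi'|^2\le\sqrt2|\phi-\phi'||\dot g|\,dt$, which implies the claim.

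(ii) By It\^o's formula, \eqref{eq:skorokhod} and $H\ge0$,
\[
|\phi_t-\psi|^2\le|\phi_s-\psi|^2+2(t-s)\big(H(\psi)+N^d\big)+2\sqrt2\int_s^t\langle\phi_r-\psi,dB_r\rangle .
\]
After localization, the claim follows from the Burkholder--Davis--Gundy and Young inequalities.
\end{proof}

The law of $\phi_t$ is the gradient flow of $\F$ for the quadratic Wasserstein distance. This is the theorem of \cite{JKO} when $H$ is smooth. It is known to extend to convex lower semicontinuous $H$, since the process and the gradient flow are both limits of their Moreau--Yosida approximations \cite{Cepa95,ASZ,AGS}. We use the following properties of this flow, taken from \cite[Sections~8.1, 10.1 and 11.2]{AGS}.

\begin{prop}\label{prop:flow}
Let $\phi_0$ be independent of $B$, with finite second moment and $\F(\phi_0)<+\infty$. There are square-integrable random vectors $v_t$, functions of $\phi_t$, such that the following hold.
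\begin{enumerate}[label={\rm(\roman*)},nosep]
\item $\F(\phi_t)+\int_0^t\E|v_s|^2\,ds=\F(\phi_0)$ for all $t\ge0$.
\item The maps $t\mapsto\E\phi_t$ and $t\mapsto\frac12\E|\phi_t|^2$ are absolutely continuous on bounded intervals, with derivatives $\E v_t$ and $\E\langle v_t,\phi_t\rangle$.
\item For a.e.\ $t$, and every law $\nu$ with finite second moment and $\F(\nu)<+\infty$, the image $X$ of $\phi_t$ under the optimal transport map to $\nu$ satisfies
\[
\E\langle v_t,\phi_t-X\rangle\le\F(\nu)-\F(\phi_t).
\]
\end{enumerate}
\end{prop}

Claim (iii) is the monotonicity on which our error estimate is built.

\subsection{The continuum problem}

Let $\mathcal D$ be the set of Lipschitz functions on $\T$ whose gradient lies a.e.\ in a compact subset of $D$.

\begin{defi}\label{def:sol}
Let $u_0\in\mathcal D$. A solution of \eqref{P} on $[0,T]$ is a function $u\in H^1(0,T;L^2(\T))$ such that $u(0)=u_0$, $u(t)\in\mathcal D$ for all $t$ and, for a.e.\ $t$ and every Lipschitz $\psi$,
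\begin{equation}\label{eq:VI}
\int_\T\partial_tu\,(u-\psi)\le\int_\T\sigma(\nabla\psi)-\int_\T\sigma(\nabla u).
\end{equation}
\end{defi}

When $\sigma$ is of class $C^1$ on $D$, this is equivalent to the weak formulation of $\partial_tu=\dive(\nabla\sigma(\nabla u))$.

From now on, $\K\subset D$ is compact and convex. We fix a compact convex set $\K'\subset D$ that contains $\K$ in its interior, and a bound $L$ for the subgradients of $\sigma$ on $\K'$. We set
\[
\tilde\sigma(\xi)=\inf_{\zeta\in\R^d}\big\{\sigma(\zeta)+L|\xi-\zeta|\big\}.
\]
This function is convex and $L$-Lipschitz on $\R^d$. It satisfies $0\le\tilde\sigma\le\sigma$, and $\tilde\sigma=\sigma$ on $\K'$.

\begin{prop}\label{prop:pde}
Let $u_0$ be Lipschitz with $\nabla u_0\in\K$ a.e.
\begin{enumerate}[label={\rm(\roman*)},nosep]
\item For every $T>0$, problem \eqref{P} has a solution. It satisfies $\nabla u(t)\in\K$ a.e.\ for all $t$, and $\int_0^T\norm{\partial_tu}_{L^2(\T)}^2dt\le C$. Moreover, \eqref{eq:VI} holds with $\tilde\sigma(\nabla\psi)$ in place of $\sigma(\nabla\psi)$.
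\item The $L^2(\T)$ distance between two solutions is nonincreasing in time. In particular the solution is unique.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The convex function $\hat\sigma=\tilde\sigma+\dist(\cdot,\K')^2$ has quadratic growth. Hence $\Sigma(u)=\int_\T\hat\sigma(\nabla u)$, extended by $+\infty$ outside $H^1(\T)$, is convex and lower semicontinuous on $L^2(\T)$. By \cite[Theorem~3.6]{Brezis}, there is $u\in H^1(0,T;L^2(\T))$ with $u(0)=u_0$, $-\partial_tu\in\partial\Sigma(u)$ and $\int_0^T\norm{\partial_tu}^2_{L^2}dt\le\Sigma(u_0)\le C$. Any two such trajectories satisfy
\[
\frac12\frac d{dt}\norm{(u-u')_+}_{L^2}^2\le\Sigma(u\wedge u')-\Sigma(u)+\Sigma(u\vee u')-\Sigma(u')=0,
\]
so the flow preserves order. It also commutes with translations and with the addition of constants. The inequalities $u_0(\cdot+z)\le u_0+\max_{\xi\in\K}\xi\cdot z$, $z\in\R^d$, therefore propagate in time, which means that $\nabla u(t)\in\K$ a.e.

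If $\psi$ is Lipschitz and $s>0$ is small, then $\psi_s=u+s(\psi-u)$ has its gradient in $\K'$. Consequently,
\[
s\int_\T\partial_tu\,(u-\psi)\le\Sigma(\psi_s)-\Sigma(u)=\int_\T\big(\tilde\sigma(\nabla\psi_s)-\tilde\sigma(\nabla u)\big)\le s\int_\T\big(\tilde\sigma(\nabla\psi)-\sigma(\nabla u)\big).
\]
This is the last claim, and it implies \eqref{eq:VI}.

(ii) Test \eqref{eq:VI} for each solution with the other, and add.
\end{proof}

By (ii), the map $u_0\mapsto u$ has a unique nonexpansive extension from the closure $\overline{\mathcal D}$ of $\mathcal D$ in $L^2(\T)$ to $C([0,T];L^2(\T))$. This defines the solution of \eqref{P} for $u_0\in\overline{\mathcal D}$. If $V$ is finite everywhere, then $\overline{\mathcal D}=L^2(\T)$.

\section{Discrete-continuum energy estimates}\label{sec:energy}

We now bound the consistency error. In this section and the next,
\[
\ell=\lceil N^{2/3}\rceil,
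\]
and $N\ge N_0$, where $N_0$ is large enough in terms of $d$, $V$ and $\K$. It matters that the two estimates below involve operators adjoint to each other.

\begin{prop}\label{prop:energy}
\begin{enumerate}[label={\rm(\roman*)}]
\item Let $w$ be Lipschitz on $\T_N$ with $\nabla w\in\K$ a.e. Then $\nabla\oR w(x)\in\K'$ for all $x$. The probability measure $\nu_w$ with density proportional to $\exp\big(-H(\phi)-\frac1{2\ell^2}|\phi-\oR w|^2\big)$ satisfies
\[
\F(\nu_w)+\frac1{2\ell^2}\int|\phi-\oR w|^2\,d\nu_w\le\int_{\T_N}\sigma(\nabla w)+\frac{CN^d}\ell .
\]
\item Let $\phi$ be a random interface with finite second moment and mean $m$, such that $\J=\F(\phi)+\frac12N^{-3}\Var(\phi)$ is finite. Then
\[
\int_{\T_N}\tilde\sigma(\nabla\oR^*m)\le\J+\frac C\ell\big(N^d+\J_+\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\xi_z=\nabla\oP w(z)$. We have $\oP\nabla w(z)\in\K$ by convexity, and $|\xi_z-\oP\nabla w(z)|\le C/\ell$ by Lemma~\ref{lem:proj}(i). Hence $\xi_z\in\K'$ for $N\ge N_0$. The same is true of
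\[
\nabla\oR w(x)=\ell^{-d}\sum_{y\in Q}\xi_{x-y}.
\]
By \ref{F1}, the left-hand side of the claimed inequality equals $N^dG_N(\nabla\oR w,\ell^{-2})$. We apply Lemma~\ref{lem:glue} with the constant fields $A_z=\xi_z$, then Theorem~\ref{thm:tension}(iii) on $\K'$, and then the Lipschitz bound for $\sigma$ on $\K'$:
\[
N^dG_N(\nabla\oR w,\ell^{-2})\le\sum_zF_\ell(\xi_z,\ell^{-2})+\frac{2dN^d}\ell\le\sum_z\sigma\big(\oP\nabla w(z)\big)+\frac{CN^d}\ell .
\]
We conclude with \eqref{eq:jensen}.

(ii) Let $g=\oM^*m$, so that $\oR^*m=\oI g$. Since $\tilde\sigma$ is Lipschitz and $\tilde\sigma\le\sigma$, Lemma~\ref{lem:proj}(ii) and \eqref{eq:jensen} give
\begin{equation}\label{eq:low}
\int_{\T_N}\tilde\sigma(\nabla\oI g)\le\sum_z\sigma(\nabla g(z))+\frac C\ell\sum_z|\nabla g(z)| .
\end{equation}
Note that $\J=\J_{0,\lambda}(\phi)$ with $\lambda=N^{-3}$. By \eqref{eq:normal} and Lemma~\ref{lem:tree}(ii),
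\[
\sum_z|\nabla g(z)|\le\sum_z|\nabla m(z)|\le C\,\E H(\phi)\le C(N^d+\J_+).
\]
The vector $\nabla g(z)$ is the mean over $Q$ of $A_z=\nabla m(z+\cdot)$. By Theorem~\ref{thm:tension}(ii), the monotonicity of $F_\ell$ in $\lambda$, and Lemma~\ref{lem:cut},
\[
\sum_z\sigma(\nabla g(z))\le\sum_zF_\ell(A_z,N^{-3})+\frac{2dN^d}\ell\le c_\ell\J+\frac{N^d\log(2\pi N^3)}{(\ell-1)^d}+\frac{2dN^d}\ell .
\]
The middle term is at most $C_dN^d/\ell$, and $c_\ell\J\le\J+C_d\J_+/\ell$. Inserting these bounds in \eqref{eq:low} proves the claim.
\end{proof}

\section{Error bounds for the discrete problem}\label{sec:error}

\subsection{Lipschitz initial data}

We can now state the main result.

\begin{theo}\label{thm:main}
Let $d\ge2$ and let $V$ satisfy \ref{H1}--\ref{H3}. Let $\K\subset D$ be compact and convex, and let $u$ be the solution of \eqref{P} with a Lipschitz datum $u_0$ such that $\nabla u_0\in\K$ a.e. Let $\phi$ be the solution of \eqref{PN} with a deterministic admissible datum $\phi_0$, and define $u_N$ by \eqref{eq:uN}. There are constants $C$ and $N_0$, depending only on $d$, $V$ and $\K$, such that the following hold for all $N\ge N_0$ and $T>0$.
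\begin{enumerate}[label={\rm(\roman*)}]
\item The mean error satisfies
\[
\E\norm{u_N-u}_{C([0,T];L^2(\T))}\le\norm{u_N(0)-u_0}_{L^2(\T)}+C(1+T)N^{-1/3}.
\]
\item For every $s>0$, with probability at least $1-\exp(-N^ds^2/(4T))$,
\[
\norm{u_N-u}_{C([0,T];L^2(\T))}\le\norm{u_N(0)-u_0}_{L^2(\T)}+C(1+T)N^{-1/3}+s .
\]
\end{enumerate}
\end{theo}

\begin{proof}
Adding the same constant to $u_N$ and $u$, we may assume $\int_\T u_0=0$. We work in lattice units, and set
\[
w_t(y)=Nu(t/N^2,y/N),\qquad y\in\T_N,\quad 0\le t\le N^2T .
\]
By Proposition~\ref{prop:pde}, we have $\nabla w_t\in\K$, $\norm{w_0}_\infty\le CN$ and $\int_0^{N^2T}\norm{\partial_tw_t}^2_{L^2(\T_N)}dt\le CN^d$. Moreover, for a.e.\ $t$ and every Lipschitz $\psi$ on $\T_N$,
\begin{equation}\label{eq:VIw}
\int_{\T_N}\partial_tw_t\,(w_t-\psi)\le\int_{\T_N}\tilde\sigma(\nabla\psi)-\int_{\T_N}\sigma(\nabla w_t).
\end{equation}

\emph{Step 1: a solution with finite free energy.} Let $\tilde\phi$ solve \eqref{PN} with the same Brownian motion as $\phi$, and with an independent initial datum of law $\nu_{w_0}$. By Proposition~\ref{prop:energy}(i),
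\[
\F(\tilde\phi_0)+\frac1{2\ell^2}\E|\tilde\phi_0-\oR w_0|^2\le CN^d .
\]
Lemma~\ref{lem:tree}(ii) with $\lambda=1/(2\ell^2)$, together with $\Var(\tilde\phi_0)\le\E|\tilde\phi_0-\oR w_0|^2$, gives
\[
\F(\tilde\phi_0)+\frac1{4\ell^2}\E|\tilde\phi_0-\oR w_0|^2\ge-\frac12\log(4\pi\ell^2).
\]
It follows that
\begin{equation}\label{eq:init}
\F(\tilde\phi_0)\le CN^d,\qquad \E|\tilde\phi_0-\oR w_0|^2\le C\ell^2N^d .
\end{equation}
In particular $\E|\tilde\phi_0|^2\le CN^{d+2}$. Let $v_t$ be given by Proposition~\ref{prop:flow} for $\tilde\phi$, and let $m_t=\E\tilde\phi_t$. For $t\le N^2T$, Proposition~\ref{prop:flow}(i) and Lemma~\ref{lem:paths}(ii) with $\psi=0$ yield
\begin{equation}\label{eq:apriori}
\F(\tilde\phi_t)\le CN^d,\qquad N^{-3}\Var(\tilde\phi_t)\le C(1+T)N^{d-1}.
\end{equation}
Lemma~\ref{lem:tree}(ii) with $\lambda=N^{-3}$ then shows that $\F(\tilde\phi_t)\ge-C(1+T)N^d$. Using Proposition~\ref{prop:flow}(i) again, we obtain
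\begin{equation}\label{eq:speed}
\int_0^{N^2T}\E|v_t|^2\,dt\le C(1+T)N^d .
\end{equation}

\emph{Step 2: the $L^2$ estimate.} Consider
\[
\mathcal E(t)=\frac12\E|\tilde\phi_t|^2-\langle m_t,\oR w_t\rangle+\frac12\norm{w_t}^2_{L^2(\T_N)} .
\]
By Lemma~\ref{lem:proj}(iii),
\begin{equation}\label{eq:Ecomp}
0\le\mathcal E(t)-\frac12\E|\tilde\phi_t-\oR w_t|^2\le C\ell^2N^d .
\end{equation}
By Proposition~\ref{prop:flow}(ii), $\mathcal E$ is absolutely continuous, and for a.e.\ $t$,
\begin{equation}\label{eq:deriv}
\mathcal E'(t)=\E\langle v_t,\tilde\phi_t-\oR w_t\rangle+\int_{\T_N}\partial_tw_t\,(w_t-\oR^*m_t).
\end{equation}

To bound the first term, let $X$ be the optimal transport image of $\tilde\phi_t$ with law $\nu_{w_t}$. We use Proposition~\ref{prop:flow}(iii), Young's inequality and Proposition~\ref{prop:energy}(i):
\begin{align*}
\E\langle v_t,\tilde\phi_t-\oR w_t\rangle
&=\E\langle v_t,\tilde\phi_t-X\rangle+\E\langle v_t,X-\oR w_t\rangle\\
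&\le\F(\nu_{w_t})-\F(\tilde\phi_t)+\frac1{2\ell^2}\E|X-\oR w_t|^2+\frac{\ell^2}2\E|v_t|^2\\
&\le\int_{\T_N}\sigma(\nabla w_t)-\F(\tilde\phi_t)+\frac{\ell^2}2\E|v_t|^2+\frac{CN^d}\ell .
\end{align*}
For the second term, we take the Lipschitz function $\psi=\oR^*m_t$ in \eqref{eq:VIw}. Proposition~\ref{prop:energy}(ii) and \eqref{eq:apriori} give
\[
\int_{\T_N}\partial_tw_t\,(w_t-\oR^*m_t)\le\F(\tilde\phi_t)-\int_{\T_N}\sigma(\nabla w_t)+\frac{C(1+T)N^d}\ell .
\]
The energies cancel when these two bounds are inserted in \eqref{eq:deriv}, and we are left with
\[
\mathcal E'(t)\le\frac{\ell^2}2\E|v_t|^2+\frac{C(1+T)N^d}\ell .
\]
We integrate this inequality and use \eqref{eq:init}, \eqref{eq:speed}, \eqref{eq:Ecomp} and $N^2/\ell\le\ell^2$. The result is
\begin{equation}\label{eq:fixed}
\E|\tilde\phi_t-\oR w_t|^2\le C(1+T)^2\ell^2N^d,\qquad 0\le t\le N^2T .
\end{equation}

\emph{Step 3: short time intervals.} Cover $[0,N^2T]$ by $n\le(1+T)N^2$ intervals $I_j=[t_j,t_{j+1}]$ of length at most $\ell^2$. Since $\nabla\oR w_{t_j}\in\K'$, we have $H(\oR w_{t_j})\le CN^d$. By Lemma~\ref{lem:paths}(ii) and \eqref{eq:fixed},
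\[
\E\sup_{t\in I_j}|\tilde\phi_t-\oR w_{t_j}|^2\le C(1+T)^2\ell^2N^d .
\]
For $t\in I_j$, the bound on $\partial_tw$ gives $\norm{w_t-w_{t_j}}^2_{L^2(\T_N)}\le C\ell^2N^d$. Combining these facts with Lemma~\ref{lem:proj}(iii), we get
\[
\E\sup_{t\in I_j}\norm{\tilde\phi_t(\lfloor\cdot\rfloor)-w_t}_{L^2(\T_N)}\le C(1+T)\ell N^{d/2}.
\]
Define
\[
Y_j=N^{-1-d/2}\sup_{t\in I_j}\norm{\phi_t(\lfloor\cdot\rfloor)-w_t}_{L^2(\T_N)},\qquad\text{so that}\qquad \max_jY_j=\norm{u_N-u}_{C([0,T];L^2(\T))}.
\]
Lemma~\ref{lem:paths}(i) gives $|\phi_t-\tilde\phi_t|\le|\phi_0-\tilde\phi_0|$. By \eqref{eq:init} and Lemma~\ref{lem:proj}(iii),
\[
N^{-1-d/2}\,\E|\phi_0-\tilde\phi_0|\le\norm{u_N(0)-u_0}_{L^2(\T)}+C\ell/N .
\]
Since $\ell/N\le2N^{-1/3}$, we conclude that
\begin{equation}\label{eq:Yj}
\E Y_j\le\norm{u_N(0)-u_0}_{L^2(\T)}+C(1+T)N^{-1/3}.
\end{equation}

\emph{Step 4: concentration.} The variables $Y_j$ and $\max_jY_j$ are continuous functions of $B$. By Lemma~\ref{lem:paths}(i), replacing $B$ by $B+g$ changes each of them by at most $\varrho\norm{\dot g}_{L^2}$, where $\varrho=\sqrt{2T}N^{-d/2}$. By Gaussian concentration \cite{Ledoux}, any such variable $Y$ satisfies
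\[
\E e^{r(Y-\E Y)}\le e^{r^2\varrho^2/2}\qquad\text{for all }r\in\R .
\]
In particular,
\[
\E\max_j(Y_j-\E Y_j)\le\varrho\sqrt{2\log n}\le C(1+T)N^{-1/3}.
\]
Together with \eqref{eq:Yj}, this proves (i). The same concentration bound, applied to $Y=\max_jY_j$, then gives (ii).
\end{proof}

\begin{rem}
\begin{enumerate}[label=(\arabic*),nosep]
\item Initial states with the required accuracy always exist. By Lemma~\ref{lem:proj}(iii) and Proposition~\ref{prop:energy}(i), $\phi_0=\oR w_0$ is admissible and satisfies $\norm{u_N(0)-u_0}_{L^2(\T)}\le CN^{-1/3}$. Random initial states independent of $B$ are covered by conditioning.
\item The exponent comes from balancing two contributions to the squared error. Smoothing at scale $\ell$ costs $(\ell/N)^2$, and the boundaries of the boxes cost $1/\ell$. The proof leaves open whether $1/3$ can be improved for all convex potentials.
\end{enumerate}
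\end{rem}

\subsection{General initial data}

If no rate is sought, the conditions on $u_0$ can be dropped.

\begin{cor}\label{cor:general}
Assume \ref{H1}--\ref{H3}. For each $N$, let \eqref{PN} start from a deterministic admissible interface, and suppose that $u_N(0)\to u_0$ in $L^2(\T)$. Then $u_0\in\overline{\mathcal D}$. If $u$ is the corresponding solution of \eqref{P}, then for every $T>0$ and every coupling of the Brownian motions,
\[
\lim_{N\to\infty}\norm{u_N-u}_{C([0,T];L^2(\T))}=0\qquad\text{almost surely}.
\]
\end{cor}

\begin{proof}
The difference quotients of $u_N(0)$ with step $1/N$ form a vector field with values in the closed convex set $\overline D$. They converge to $\nabla u_0$ in the sense of distributions. Hence $\nabla(\zeta*u_0)\in\overline D$ for every smooth mollifier $\zeta$. Since $0\in D$, the functions $(1-\varepsilon)\zeta*u_0$, $\varepsilon\in(0,1)$, belong to $\mathcal D$. Therefore $u_0\in\overline{\mathcal D}$.

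Given $\varepsilon>0$, choose $u_0'\in\mathcal D$ with $\norm{u_0-u_0'}_{L^2(\T)}\le\varepsilon$, and let $u'$ be the corresponding solution. Theorem~\ref{thm:main}(ii) with $s=\varepsilon$ and the Borel--Cantelli lemma show that $\limsup_N\norm{u_N-u'}_{C([0,T];L^2(\T))}\le2\varepsilon$ almost surely. Since $\norm{u-u'}_{C([0,T];L^2(\T))}\le\varepsilon$, the claim follows by letting $\varepsilon\to0$ along a sequence.
\end{proof}

\section{Application to nearest-neighbour interface models}\label{sec:appl}

The classical models have $V(\xi)=\sum_{i=1}^dW(\xi_i)$. Assumptions \ref{H1}--\ref{H3} hold as soon as $W:\R\to\R\cup\{+\infty\}$ is convex, lower semicontinuous, finite near $0$, and tends to $+\infty$ at infinity. Then $D=I^d$, where $I$ is the interior of $\{W<+\infty\}$.

\begin{cor}\label{cor:nn}
Let $W$ be as above. Let $u_0$ be Lipschitz, with all partial derivatives in a compact subinterval of $I$, and let $\phi_0(x)=Nu_0(x/N)$. For $N\ge N_0$ and $T>0$, with probability at least $1-\exp\big(-N^{d-2/3}/(4T)\big)$,
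\[
\norm{u_N-u}_{C([0,T];L^2(\T))}\le C(1+T)N^{-1/3},
\]
where $C$ and $N_0$ depend only on $d$, $W$ and the subinterval.
\end{cor}

\begin{proof}
The increments of $\phi_0$ lie in the same subinterval, so $\phi_0$ is admissible. Moreover $\norm{u_N(0)-u_0}_{L^2(\T)}\le C/N$. Apply Theorem~\ref{thm:main}(ii) with $s=N^{-1/3}$.
\end{proof}

\begin{exe}[The $p$-Laplacian with noise]
For $W(r)=|r|^p/p$ with $p>1$, problem \eqref{PN} is
\[
d\phi_t(x)=\sum_{y\sim x}|\phi_t(y)-\phi_t(x)|^{p-2}\big(\phi_t(y)-\phi_t(x)\big)\,dt+\sqrt2\,dB_t(x).
\]
For $p=1$ it is the total variation flow with noise, whose equilibrium is the real-valued solid-on-solid model. For every $p\ge1$, Corollary~\ref{cor:nn} applies to all Lipschitz profiles, and Corollary~\ref{cor:general} to all profiles in $L^2(\T)$.
\end{exe}

\begin{exe}[Random Lipschitz functions]
Let $W=0$ on $[-1,1]$ and $W=+\infty$ elsewhere. Then \eqref{PN} is Brownian motion with normal reflection in the set of $1$-Lipschitz functions on $\Lambda_N$, and $\sigma$ is purely entropic. The rate $N^{-1/3}$ holds when $\max_i\norm{\partial_iu_0}_\infty<1$. Almost sure convergence holds whenever $\max_i\norm{\partial_iu_0}_\infty\le1$, which allows regions of maximal slope. Theorem~\ref{thm:main} also covers this model on the triangular lattice, which corresponds to $d=2$ and $V(\xi)=W(\xi_1)+W(\xi_2)+W(\xi_1-\xi_2)$.
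\end{exe}

\begin{exe}[Asymmetric and barrier potentials]
The Toda potential $W(r)=e^r-r$ is not even. It grows exponentially on one side and linearly on the other. The potential $W(r)=-\log(1-r^2)$ blows up at $r=\pm1$. Both fall under Corollaries~\ref{cor:general} and~\ref{cor:nn}.
\end{exe}

\end{document}
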